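# Extremal Frobenius pull backs of principal $G$-bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group in characteristic $p>0$ and let $E$ be a principal $G$-bundle on a normal projective variety. For every $N$ we find the optimal linear bounds for the Harder–Narasimhan type of the $N$-th Frobenius pull back of $E$, with no restriction on $G$ or $p$. On a curve these bounds are given by the homomorphisms $\mathrm{SL}_2\to G$ whose weights on $\mathfrak g$ are less than $2p^N$. For $N=1$ they reduce to a single vector, the characteristic of a complex nilpotent orbit, and this vector is attained on every curve of genus at least two.

## 0. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$ and let $F$ denote the Frobenius morphism. If $E$ is a semistable vector bundle of rank $r$ on a curve of genus $g\ge2$, then consecutive Harder–Narasimhan slopes of $F^*E$ differ by at most $2g-2$ (see [SB], [Su]). Hence the polygon of $F^*E$ lies under the polygon of an oper (see [JP], and [Wa] for iterated pull backs). This bound is attained for $r\le p$, but not for $r>p$ (see [Zh]).

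Now let $G$ be a connected reductive group and let $E$ be a principal $G$-bundle on a normal projective variety $X$. The role of the polygon is played by the Harder–Narasimhan type $\nu(E)$, which is a dominant rational cocharacter. We write $a\le b$ if $b-a$ is a non-negative combination of simple coroots, and we set
$$\nu_N(E)=p^{-N}\,\nu((F^N)^*E).$$
Langer proved that this sequence becomes constant ([La], Theorem 5.1). He also bounded its final value $\nu_\infty(E)$ for semistable $E$ ([La], Theorem 6.3 and Corollary 6.6), and deduced from this estimate his boundedness theorem. The estimate grows with the rank of $G$ and it does not distinguish between different values of $N$. Our aim is to replace it by the optimal one, for each $G$, $p$ and $N$, and for bundles that need not be semistable.

Let $\mathfrak g_{\mathbb C}$ be the complex semisimple Lie algebra with the root system of $G$. The set $\{x\in\mathfrak g_{\mathbb C}:(\operatorname{ad}x)^{2p}=0\}$ is the closure of one nilpotent orbit (see 5.3). Let $h_p$ be the characteristic of this orbit, i.e., the dominant semisimple element of an associated $\mathfrak{sl}_2$-triple.

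**Theorem 0.1.** *Let $X$ be a smooth projective curve of genus $g\ge 2$. Then every principal $G$-bundle $E$ on $X$ satisfies*
$$\nu(F^*E)\le p\,\nu(E)+(g-1)h_p .$$
*On every such curve equality holds for some semistable $E$.*

If $p$ is at least the Coxeter number, then $h_p=2\rho^\vee$ is the sum of the positive coroots. For $\mathrm{GL}_r$ the orbit has partition $(p,\dots,p,b)$ with $0\le b<p$. For $E_8$ and $p=2,3,5,7$ it is $4A_1$, $2A_2+2A_1$, $A_4+A_3$ and $A_6+A_1$, respectively.

Let $\mathcal D_N$ be the finite set of dominant cocharacters $h$ such that $\langle\alpha,h\rangle<2p^N$ for all roots $\alpha$ and $h(s)=\phi(\operatorname{diag}(s,s^{-1}))$ for some homomorphism $\phi\colon\mathrm{SL}_2\to G$.

**Theorem 0.2.** *Let $X$ be a smooth projective curve of genus $g\ge2$ and let $N\ge1$. For every principal $G$-bundle $E$ and every dominant weight $\lambda$ we have*
$$\langle\lambda,\nu((F^N)^*E)\rangle\le p^N\langle\lambda,\nu(E)\rangle+(g-1)\max_{h\in\mathcal D_N}\langle\lambda,h\rangle .$$
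*On the plane curve $x^n-x=y^{n-1}$ with $n=2p^N$, for every $h\in\mathcal D_N$ there is a semistable $E$ with $\nu(E)=0$ and $\nu((F^N)^*E)=(g-1)h$.*

Now let $X$ have dimension $d$. Take the $d$ slopes that form $\nu_\infty(\Omega_X)$, replace the negative ones by $0$, and call the result $w=(w_1\ge\dots\ge w_d)$. In Definition 2.2 we introduce sets $\Sigma_N(w)$ of dominant rational cocharacters. They are defined in purely group theoretic terms and satisfy $\Sigma_N(cw)=c\Sigma_N(w)$.

**Theorem 0.3.** *Let $E$ be a principal $G$-bundle on a normal projective variety $X$.*

1. *For every $N$ and every dominant weight $\lambda$,*
$$\langle\lambda,\nu_N(E)\rangle\le\langle\lambda,\nu(E)\rangle+\sup_{\pi\in\Sigma_N(w)}\langle\lambda,\pi\rangle .$$
2. *This is optimal whenever all $w_i>0$: for each $\pi\in\Sigma_N(w)$ there are $c>0$, a smooth polarized variety with invariant $cw$, and a $G$-bundle on it with $\nu=0$ and $\nu_N=c\pi$.*
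3. *If $\tilde\alpha$ is the highest root of a simple factor of $G$, then*
$$\langle\tilde\alpha,\nu_N(E)\rangle\le\langle\tilde\alpha,\nu(E)\rangle+w_1+\dots+w_d .$$
*In particular, $\mu_{\max}(E(\mathfrak g))\le w_1+\dots+w_d$ for semistable $E$.*

Thus the estimate needed for boundedness holds with a constant that is independent of the group.

For comparison, Langer's argument gives $\nu_\infty(E)\le\nu(E)+w_1\rho^\vee/p$ for semistable $E$ (see the remark after Corollary 5.1). On a curve this is attained only if $p$ is at least the Coxeter number. We know of no better earlier bound for general $G$. Coiai and Holla [CH] bound the instability of associated bundles by a different method, and Trivedi [Tr] compares the canonical reductions of $E$ and $F^*E$ for large $p$. For $N\ge2$ we do not decide whether $\mathcal D_N$ always has a greatest element, and we prove optimality only on special curves.

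In the proof we approximate a destabilizing reduction by the nearest filtration that is Griffiths transversal to all Frobenius descent data at once. This is modelled on Simpson's filtration [Si]. The associated graded object carries a homomorphism from an infinitesimal additive group to $G$. We then estimate degrees by means of invariants, as in [RR], and apply Kempf's theory [Ke] to this homomorphism.

The group theoretic step is a Jacobson–Morozov theorem valid for all $p$ and $N$ (Theorem 3.3). For $N=1$ and good $p$, homomorphisms of this kind are known from the work of Seitz [Se] and McNinch [Mc]. Our proof uses two classical devices: the deformation of $\alpha_q$ to $\mu_q$, and the invariance of the canonical reduction of a homogeneous bundle.

Section 1 collects facts on filtrations. Sections 2 and 3 contain the group theory, and Section 4 the main estimate. The inequalities are derived in Section 5 and the extremal bundles are constructed in Section 6.

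*Notation.* Degrees on $X$ are computed with fixed ample divisors $H_1,\dots,H_{d-1}$. As in [La], bundles and their reductions need only be defined outside a closed subset of codimension $\ge2$. For a vector bundle $\mathcal V$ we set $L_{\max}(\mathcal V)=\lim p^{-N}\mu_{\max}((F^N)^*\mathcal V)$.

We fix a maximal torus and a Borel subgroup $T\subset B\subset G$, with Weyl group $W$, and we put $A=X_*(T)\otimes\mathbb R$. If $E_P$, with $P\supset B$, is the canonical reduction of $E$, then $\nu(E)\in A$ is the vector killed by the roots of the Levi subgroup of $P$ and such that $\langle\chi,\nu(E)\rangle=\deg E_P(\chi)$ for all characters $\chi$ of $P$. The letter $q$ always denotes a power of $p$.

## 1. Preliminaries

**1.1.** Fix a closed embedding $G\subset\mathrm{GL}(V)$. Each $a\in A$ grades $V$ by real weights, so it defines a decreasing filtration $V_a^{\ge c}$. Let $\mathcal B(G)$ be the set of $G(k)$-translates of these filtrations. We use the following standard facts (see [Co], Chapter 4).

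Each $x\in\mathcal B(G)$ is conjugate to a unique dominant $x^+\in A$, its *type*. We call $x$ rational if $x^+$ is rational. The scheme theoretic stabilizer $P(x)$ is a smooth parabolic subgroup. Any two filtrations lie in a common translate of $A$. We set
$$(x,y)=\sum_{b,c}bc\,\dim\operatorname{gr}^b_x\operatorname{gr}^c_yV,\qquad V^{\ge c}_{x+y}=\sum_bV_x^{\ge b}\cap V_y^{\ge c-b}.$$
On $A$ these are a $W$-invariant rational scalar product and the usual sum. We use the scalar product to identify weights with elements of $A$. We have
$$(x,y)\le(x^+,y^+),\qquad(x,y+z)\ge(x,y)+(x,z).\tag{1.1.1}$$

The formula $\operatorname{dist}(x,y)^2=|x|^2+|y|^2-2(x,y)$ makes $\mathcal B(G)$ a complete CAT(0) space with geodesics $(1-s)x+sy$. So a non-empty closed convex set $C$ contains a unique point $y$ nearest to $x$, the *projection* of $x$, and
$$\operatorname{dist}(y,z)^2\le\operatorname{dist}(x,z)^2-\operatorname{dist}(x,y)^2\quad\text{for } z\in C.\tag{1.1.2}$$
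If $\operatorname{dist}(x,y)\le r$, then $V_x^{\ge c+r}\subset V_y^{\ge c}$ for all $c$.

An additive map $V\to V$ *has $x$-weights $\ge b$* if it sends each $V_x^{\ge c}$ into $V_x^{\ge c+b}$. Such lower bounds add when the filtrations are added. The condition defines a closed convex set of filtrations $x$.

**1.2.** For a subtorus $S\subset T$, the filtrations fixed by $S$ are those in $\mathcal B(Z_G(S))$. For $a\in A$ let $L_a$ be the centralizer of $a$. To an element of $\mathcal B(L_a)$ one can add any real multiple of $a$, and the pairing is linear in this multiple.

Any $x\in\mathcal B(G)$ induces a filtration $\operatorname{gr}_ax\in\mathcal B(L_a)$ of $\operatorname{gr}_aV=V$. It has the same type as $x$, and $(\operatorname{gr}_ax,a)=(x,a)$. If $\eta\in\mathcal B(L_a)$ and $s>0$ is small, then $a+s\eta$ refines $a$ and
$$(x,a+s\eta)=(x,a)+s(\operatorname{gr}_ax,\eta).$$
Consequently, if $a$ is the projection of $x$ to $C$ and $a+s\eta\in C$ for small $s>0$, then
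$$(\operatorname{gr}_ax-a,\eta)\le0.\tag{1.2.1}$$

**1.3.** Let $K=k(X)$ and $K_N=(K^{\rm sep})^{1/p^N}$, so that $\bar K=\bigcup K_N$. Let $E$ be a $G$-bundle. A trivialization of $E$ over $K_0$ identifies the geometric generic fibre of $E(V)$ with $V_{\bar K}$. We put $\mathcal B=\mathcal B(G_{\bar K})$. Fields of definition refer to the $K$-structure given by $E$.

On the normalization of $X$ in a finite extension $K'/K$ we compute degrees with the pulled back polarization and divide them by $[K':K]$. For $K'=K^{1/p^N}$ this cover is $F^N$, and the usual degree gets divided by $p^N$.

A subspace of $V_{\bar K}$ defines a subbundle on some cover, so it has a degree. For $x\in\mathcal B$ and $c_0\gg0$ we set
$$\deg x=\sum_cc\deg\operatorname{gr}_x^cV=-c_0\deg V+\int_{-c_0}^{c_0}\deg V_x^{\ge c}\,dc .$$
Degrees of subspaces are bounded from above, because $E(V)$ embeds into a sum of copies of a line bundle. By the integral formula, $\deg$ is therefore upper semicontinuous on $\mathcal B$.

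A filtration $y\in\mathcal B$ of type $a$ is a reduction of $E$ to $P(a)$ on some cover. Let $E_L$ be the induced $L_a$-bundle. Saturation does not decrease degrees, so
$$\deg_Ex\le\deg_{E_L}(\operatorname{gr}_yx).\tag{1.3.1}$$

Let $x_N\in\mathcal B$ be the filtration of type $\nu_N(E)$ given by the canonical reduction of $(F^N)^*E$.

**Lemma 1.4.**

1. *If $x\in\mathcal B$ is defined over $K_N$, then $\deg x\le(x,x_N)\le(x^+,\nu_N(E))$. Moreover, $\deg x_N=|x_N|^2$.*
2. *For every rational dominant $\lambda\in A$ there is a rational $x$, defined over $K^{1/p^N}$, with $x^+\le\lambda$ and $\deg x=(\lambda,\nu_N(E))$.*

*Proof.* The Levi bundle $E_L$ of $x_N$ is semistable and remains so on separable covers (see [Be], or [La], Theorem 2.6 and Lemma 2.9). Write $\operatorname{gr}_{x_N}x$ as the sum of a part central in $L$ and a part in the derived group. The first has degree $(x,x_N)$, by the definition of the type. The second has degree $\le0$. So (1) follows from (1.3.1).

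For (2), average $\lambda$ over the Weyl group of $L$. The result is dominant and central in $L$, and together with the canonical reduction it defines the required $x$, Q.E.D.

**1.5.** By [La], Theorem 5.1, for large $N$ the Levi bundle is strongly semistable and $x_N=x_\infty$ does not depend on $N$. By [RR], Theorem 3.23, for any $G$-module $M$ the filtration of $E(M)$ by the weights of $x_\infty$ then has strongly semistable quotients. Their slopes are these weights, and they stay semistable on all finite covers. In particular,
$$L_{\max}(E(\mathfrak g))=\max_\alpha\langle\alpha,\nu_\infty(E)\rangle .$$

## 2. Graded homomorphisms

In this section and the next one, $k$ can be any algebraically closed field of characteristic $p$. We will also use the results over $\bar K$.

**2.1.** Set $\Lambda_N=(\mathbb Z[1/p]\cap[0,p^{-N}))^d$ and
$$R=k[t_1^{1/p^\infty},\dots,t_d^{1/p^\infty}]/(t_1,\dots,t_d)=\bigoplus_{I\in\Lambda_0}k\,t^I .$$
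Addition makes $\mathbb H=\operatorname{Spec}R$ a group scheme. It is the inverse limit of the groups $\alpha_q^d$ with coordinates $t_i^{1/q}$. Let $\mathbb H_N$ be the kernel of $\mathbb H\to\alpha_{p^N}^d$.

A homomorphism $\psi\colon\mathbb H\to G$ is an element $\sum\psi_It^I\in G(R)$, with $\psi_I\in\operatorname{End}V$, such that $\psi(t+t')=\psi(t)\psi(t')$. We use the following terms.

- $\psi$ has *level $N$* if it is trivial on $\mathbb H_N$, i.e., it factors through $\alpha_{p^N}^d$.
- A filtration is *$(\psi,N)$-invariant* if it is preserved by $\psi(\mathbb H_N)$, i.e., by all $\psi_I$ with $I\in\Lambda_N$. For $N=0$ we call it *$\psi$-invariant*.
- For $v\in\mathbb Q_{\ge0}^d$, a filtration $\sigma$ is *$v$-contracting* if each $\psi_I$ has $\sigma$-weights $\ge v\cdot I$.

**Definition 2.2.** A *grading* of $\psi$ is a tuple of rational vectors $\nu_1,\dots,\nu_d\in A$ such that each $\psi_I$ is homogeneous of $\nu_i$-weight $-I_i$. Set $\nu_v=\sum v_i\nu_i$. The graded homomorphism is *$v$-semistable* if $(\nu_v,\eta)\le0$ for all $\psi$-invariant $\eta\in\mathcal B(L_{\nu_v})$.

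Let $\nu_v^{(N)}$ be the projection of $\nu_v$ to the cone of $(\psi,N)$-invariant filtrations in $\mathcal B(L_{\nu_v})$. We define $\Sigma_N(v)$ as the set of types of $\nu_v^{(N)}$ for all $v$-semistable graded homomorphisms.

For $\eta$ in this cone, $\nu_v^{(N)}+s\eta$ also lies in the cone. Minimality of the distance gives
$$(\nu_v,\eta)\le(\nu_v^{(N)},\eta),\qquad(\nu_v,\nu_v^{(N)})=|\nu_v^{(N)}|^2.\tag{2.2.1}$$
So $v$-semistability means that $\nu_v^{(0)}=0$. It implies that $\nu_v$ is orthogonal to the centre of $G$.

The homomorphisms with a given grading form an algebraic set. The type of $\nu_v^{(N)}$ depends only on which of the finitely many parabolic subgroups containing $T$ contain an $L_{\nu_v}$-conjugate of $\psi(\mathbb H_N)$. These are constructible conditions. Hence neither $\nu_v^{(N)}$ nor $\Sigma_N(v)$ changes when the algebraically closed field is enlarged.

**Lemma 2.3.**

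1. *If $\psi$ is $v$-semistable, then $-\nu_v$ is the unique shortest $v$-contracting filtration in $\mathcal B(G)$.*
2. *Let $\theta$ be a homomorphism with grading $z_1,\dots,z_d$. Let $S\subset T$ be a subtorus containing the $z_i$, for which all non-zero $\theta_I$ are eigenvectors. After conjugating $\theta$ by $Z_G(S)$, its shortest $v$-contracting filtration $\sigma$ is a rational vector in $A$. The components $\psi_I$ of $\theta_I$ of $\sigma$-weight $v\cdot I$ then form a homomorphism $\psi$, which has a $v$-semistable grading with $\nu_v=-\sigma$.*

*Proof.* (1) If $\sigma$ is $v$-contracting, then so is $\bar\sigma=\operatorname{gr}_{\nu_v}\sigma$. Hence $\bar\sigma+\nu_v$ is $\psi$-invariant, and $(\nu_v,\bar\sigma)\le-|\nu_v|^2$. So $|\sigma|\ge|\nu_v|$. Uniqueness follows from convexity.

(2) The set of $v$-contracting filtrations is closed, convex and $S$-stable, and it contains $-\sum v_iz_i$. Its shortest element $\sigma$ is therefore fixed by $S$, and we can move it into $A$ by $Z_G(S)$. It is rational, being the shortest vector of a rational polyhedron.

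After clearing denominators, $\psi$ is the limit of the homomorphisms $\sigma(s)\theta(s^{-v_1}t_1,\dots,s^{-v_d}t_d)\sigma(s)^{-1}$ for $s\to0$. So it is a homomorphism to $G$. If $\eta\in\mathcal B(L_\sigma)$ is $\psi$-invariant, then $\sigma+s\eta$ is $v$-contracting for $\theta$ when $s>0$ is small. Thus $(-\sigma,\eta)\le0$ by (1.2.1).

Let $A_0\subset A$ be the common kernel of the $T$-weights occurring in the $\psi_I$. By the last inequality $\sigma\perp A_0$. The orthogonal projections $\nu_i$ of the $z_i$ to $A_0^\perp$ form a grading of $\psi$, and $\sigma+\nu_v\in A_0\cap A_0^\perp=0$, Q.E.D.

**Lemma 2.4.** *If $\psi$ is $v$-semistable, then $\langle\alpha,\nu_v^+\rangle\le\max_iv_i/p$ for every simple root $\alpha$.*

*Proof.* We can assume that $\nu_v$ is dominant and $\langle\alpha,\nu_v\rangle>0$. Let $\eta$ be the fundamental coweight of $\alpha$. Then $(\nu_v,\eta)>0$, so $\psi^{-1}(P(\eta))$ is a proper subgroup of $\mathbb H$.

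Write $\psi=\prod_\beta x_{-\beta}(f_\beta)\cdot\psi'$, where $\psi'\in P(\eta)(R)$ and $\beta$ runs over the roots of the unipotent radical of $P(\eta)$. By homogeneity each non-zero $f_\beta$ is a multiple of a monomial $t^I$ with $v\cdot I=\langle\beta,\nu_v\rangle\ge\langle\alpha,\nu_v\rangle$. These monomials generate the ideal of our subgroup. One of least total degree must satisfy $(t+t')^I=t^I+t'^I$. So it equals $t_i^{1/p^j}$ for some $i$ and some $j\ge1$, Q.E.D.

## 3. The alcove bound and homomorphisms from $\mathrm{SL}_2$

A graded homomorphism $\psi$ is contracted to $1$ by $-\sum\nu_i$. So it is a product of root elements, and by homogeneity
$$\psi=\prod_\alpha x_\alpha(c_\alpha t^{I(\alpha)}),\qquad I(\alpha)_i=-\langle\alpha,\nu_i\rangle,\tag{3.0.1}$$
where $c_\alpha\in k$ and $\alpha$ runs over the roots with $I(\alpha)\in\Lambda_0\setminus\{0\}$. If $d=1$, we write $\nu=\nu_1$ and omit $v=1$ from the terminology.

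**Proposition 3.1.** *Let $\psi$ be $v$-semistable for $v=(1,0,\dots,0)$. Then $|\langle\alpha,\nu_1\rangle|\le1$ for all roots $\alpha$. If $d=1$, the inequalities are strict.*

*Proof.* Choose $q$ such that $\psi$ factors through $\alpha_q^d$, with coordinates $s_i=t_i^{1/q}$, and such that $q\nu_i\in X_*(T)\otimes\mathbb Z_{(p)}$. We write $\psi$ as a function of $s$. Let $U$ be the unipotent group whose roots are those with $q\langle\alpha,\nu_i\rangle\in\mathbb Z_{\le0}$ for all $i$, not all zero. By (3.0.1), $\psi$ takes values in $U$.

Let $k'$ be an algebraic closure of $k((\varpi))$ and let $\mathcal O$ be its valuation ring. For $\zeta\in\mu_q^d$ put
$$D(\zeta)=\prod_i(q\nu_i)(\zeta_i)^{-1},\qquad\Psi(\zeta)=\psi\Big(\frac{\zeta-1}{\varpi}\Big)D(\zeta).$$
Since $D(\zeta)\psi(s)D(\zeta)^{-1}=\psi(\zeta s)$, the map $\Psi\colon\mu_q^d\to UT$ is a homomorphism over $k'$. The group $U$ has a $T$-stable central series whose quotients are root groups, and representations of $\mu_q^d$ have no first cohomology. Hence $\Psi=uDu^{-1}$ for some $u\in U(k')$. If we substitute $\zeta=1+\varpi s$, the coefficients of $\Psi$ lie in $\operatorname{End}V\otimes\mathcal O$ and reduce to those of $\psi$.

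Take any $b\in\nu_1+X_*(T)$. The filtration $u\cdot b$ of $V_{k'}$ specializes to a filtration $\sigma\in\mathcal B(G)$ of the same type. We claim that $\sigma$ is $v$-contracting.

It is $\psi$-invariant, because $u\cdot b$ is invariant under $\Psi$. Since $\psi_I=\psi_{(I_1,0,\dots,0)}\psi_{(0,I_2,\dots,I_d)}$, it suffices to show that for $0<j<q$ the coefficient of $s_1^j$ in $\psi$ has $\sigma$-weights $\ge j/q$.

Decompose $V$ according to the $\nu_1$-weights modulo $\frac1q\mathbb Z$. This decomposition is preserved by $UT$, so we can work in one summand $V'$. Let $\Psi_j$ be the coefficient of $s_1^j$ in $\Psi$. If $V_\chi$ is a weight space, then $\Psi_j$ acts on $uV_\chi$ as the scalar $\varpi^j\binom nj$, where $n=-q\langle\chi,b\rangle$. On the subquotient $(V')^{\ge c}/(V')^{\ge c+j/q}$ of the filtration $u\cdot b$, these numbers $n$ belong to a set $\{n_0,\dots,n_0+j-1\}\subset\mathbb Z_{(p)}$. So $\binom{n-n_0}j=0$, and Vandermonde's identity shows that on this subquotient
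$$\Psi_j=-\sum_{i<j}\binom{-n_0}{j-i}\varpi^{j-i}\,\Psi_i .$$
All $\Psi_i$ preserve the lattice induced by $V\otimes\mathcal O$. Hence $\Psi_j$ reduces to zero on the subquotient, which proves the claim.

By Lemma 2.3 we get $|\nu_1|\le|b|$. For $b=\nu_1-\alpha^\vee$ this says that $\langle\alpha,\nu_1\rangle\le1$.

Now let $d=1$ and suppose that $\langle\alpha,\nu\rangle=1$. The subgroup $G_\alpha$ generated by the root groups of $\pm\alpha$ centralizes $D$ and preserves the summands $V'$. So the above argument applies with $u$ replaced by $um$, for any $m\in G_\alpha(k')$. The filtrations $um\cdot\nu$ form a complete curve in $(G/P(\nu))_{k'}$. Their specializations are contracting and have length $|\nu|$, so by Lemma 2.3 they all equal one point. But a hyperplane section defined over $k$ and missing this point meets the curve. This is a contradiction, Q.E.D.

**Lemma 3.2.** *Let $d=1$ and let $\psi$ be a graded homomorphism that factors through $\alpha_q$. If $|\langle\alpha,\nu\rangle|<1$ for all roots, then (3.0.1), written in the variable $s=t^{1/q}$, defines a homomorphism $\tilde\psi\colon\mathbb G_a\to G$.*

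*Proof.* The root coordinates of $\tilde\psi(s)\tilde\psi(s')$ and $\tilde\psi(s+s')$ are homogeneous polynomials of degree $-q\langle\alpha,\nu\rangle<q$. They agree modulo $(s^q,s'^q)$, so they are equal, Q.E.D.

**Theorem 3.3.** *Let $d=1$ and $q=p^N$. A dominant vector $\nu$ is the grading of a semistable homomorphism of level $N$ if and only if $2q\nu\in\mathcal D_N$. If $2q\nu$ comes from $\phi\colon\mathrm{SL}_2\to G$, one can take*
$$\psi=\phi\begin{pmatrix}1&0\\t^{1/q}&1\end{pmatrix}.$$

*Proof.* Let $\psi$ be semistable of level $N$. By Proposition 3.1 we have $\langle\alpha,2q\nu\rangle<2q$ for all roots, and Lemma 3.2 gives $\tilde\psi$. Let $G'\supset T$ be the connected reductive subgroup whose roots are those with $q\langle\alpha,\nu\rangle\in\mathbb Z$. It contains the image of $\tilde\psi$. By semistability $\nu$ is orthogonal to its centre.

The vector $q\nu$ defines a cocharacter of the adjoint group $\bar G$ of $G'$. So we get a homomorphism from the lower triangular subgroup $B^-\subset\mathrm{PGL}_2$:
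$$\beta\colon B^-\to\bar G,\qquad\begin{pmatrix}z&0\\0&1\end{pmatrix}\mapsto(q\nu)(z),\qquad\begin{pmatrix}1&0\\s&1\end{pmatrix}\mapsto\tilde\psi(s).$$
Let $\mathcal F$ be the associated homogeneous $\bar G$-bundle on $\mathbb P^1=\mathrm{PGL}_2/B^-$.

The canonical reduction of $\mathcal F$ is unique, hence homogeneous. It is therefore given by a parabolic subgroup $Q\subset G'$ containing $\nu$ and $\tilde\psi$. After conjugating by the centralizer of $\nu$ we have $T\subset Q$. Let $\chi$ be the sum of the roots of $Q$ and let $\eta\in A$ correspond to $\chi$. Then $Q=G'\cap P(\eta)$, so $\eta$ is $\psi$-invariant. The degree of the canonical parabolic is $2\langle\chi,q\nu\rangle=2q(\eta,\nu)\le0$. Thus $\mathcal F$ is semistable.

Bundles on $\mathbb P^1$ reduce to a maximal torus [Ha], and $\bar G$ is semisimple. Hence $\mathcal F$ is trivial. Since every morphism $\mathbb P^1\to\bar G$ is constant, the action of $\mathrm{PGL}_2$ on $\mathcal F$ is given by a homomorphism $\mathrm{PGL}_2\to\bar G$ extending $\beta$. As $\mathrm{SL}_2$ is simply connected, this lifts to a homomorphism $\phi$ from $\mathrm{SL}_2$ to the derived group of $G'$. Its cocharacter is $2q\nu$.

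Conversely, let $\phi$ have cocharacter $2q\nu\in\mathcal D_N$ and define $\psi$ as in the statement. Let $\eta\in\mathcal B(L_\nu)$ be $\psi$-invariant. After conjugating by $L_\nu$ we have $\eta\in A$. The restriction of $\phi$ to the lower unipotent group is a product $\prod x_\alpha(c_\alpha s^{-q\langle\alpha,\nu\rangle})$ in which all exponents are less than $q$. So invariance under $\psi$ forces $c_\alpha=0$ whenever $\langle\alpha,\eta\rangle<0$.

It follows that each $V_\eta^{\ge c}$ is stable under the lower triangular subgroup of $\mathrm{SL}_2$. Its determinant is then a lowest weight vector, so the sum of its $\nu$-weights is $\le0$. For $V$ itself this sum is $0$. Therefore $(\nu,\eta)\le0$, Q.E.D.

The homomorphisms that arise in Section 4 can have any level, whatever $N$ is. The next proposition lowers the level to $N$.

**Proposition 3.4.** *Let $d=1$, let $\psi$ be semistable, and let $x\in\mathcal B(L_\nu)$ be $(\psi,N)$-invariant. Then $(x,\nu)\le(x^+,h)/2p^N$ for some $h\in\mathcal D_N$.*

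*Proof.* Let $\delta$ be the projection of $x$ to the cone of $\psi$-invariant filtrations in $\mathcal B(L_\nu)$. We can assume that $\delta\in A$. Semistability gives $(\delta,\nu)\le0$. Let $\psi'$ be the composition of $\psi$ with $P(\delta)\to L_\delta$, and put $x'=\operatorname{gr}_\delta x$ and $M=L_\nu\cap L_\delta$. Then $x'$ is $(\psi',N)$-invariant and $(x',\nu)=(x,\nu)$. By (1.2.1),
$$(x'-\delta,\eta)\le0\quad\text{for all $\psi'$-invariant }\eta\in\mathcal B(M).\tag{3.4.1}$$

Let $\sigma_1\in\mathcal B(G)$ be the shortest filtration for which $\psi'_I$ has weights $\ge I$ for all $I\in\Lambda_N$. By uniqueness it lies in $\mathcal B(M)$, and we can assume that $\sigma_1\in A$. The filtrations $\sigma_1\pm s\delta$ and $\sigma_1+sx'$ satisfy the same condition for $s>0$. Hence
$$(\sigma_1,\delta)=0,\qquad(\sigma_1,x')\ge0 .$$

By Proposition 3.1 and Lemma 3.2, $\psi'$ extends to a homomorphism $\mathbb G_a\to G$. The points of its image commute with all $\psi'_I$, so they fix $\sigma_1$. Since $\mathbb G_a$ is reduced, $\sigma_1$ is $\psi'$-invariant.

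The composition $\psi''$ of $\psi'$ with $P(\sigma_1)\to L_{\sigma_1}$ has level $N$. Let $\sigma_2$ be its shortest contracting filtration. By Lemma 2.3, after conjugating by $M\cap L_{\sigma_1}$ we have $\sigma_2\in A$, and $-\sigma_2$ is the grading of a semistable homomorphism of level $N$. As before, $(\sigma_2,\delta)=0$.

For $m\gg0$ the filtration $\eta=\nu+m\sigma_1+\sigma_2$ is $\psi'$-invariant. So (3.4.1) and (1.1.1) give
$$0\ge(x',\nu)+m(x',\sigma_1)+(x',\sigma_2)-(\delta,\nu)\ge(x,\nu)+(x',\sigma_2).$$
Thus $(x,\nu)\le(x^+,(-\sigma_2)^+)$, and we conclude by Theorem 3.3, Q.E.D.

## 4. Transversal filtrations

**4.1.** Choose a separating transcendence basis $u_1,\dots,u_d$ of $K/k$. Setting $t_i^{1/q}=1\otimes u_i^{1/q}-u_i^{1/q}\otimes1$ identifies $\bar K\otimes_{K_0}\bar K$ with $R_{\bar K}$. For $f\in\bar K$ write
$$\tau(f)=1\otimes f=\sum\partial_I(f)\,t^I .$$
The maps $\partial_I$ are $K_0$-linear and commute with $\operatorname{Aut}(\bar K/K)$. They induce operators $\nabla_I$ on $E(V)_K\otimes_K\bar K=V_{\bar K}$. For $\nabla(t)=\sum\nabla_It^I$ we have the Leibniz rule and the composition rule
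$$\nabla(t)(f\xi)=\tau(f)\,\nabla(t)\xi,\qquad\nabla(t)\nabla(t')=\nabla(t+t').$$
By faithfully flat descent, a subspace is defined over $K_N$ if and only if it is preserved by all $\nabla_I$ with $I\in\Lambda_N$.

For $\epsilon\ge0$ let $C_\epsilon\subset\mathcal B$ be the set of filtrations $y$ such that every $\nabla_I$ has $y$-weights $\ge-\epsilon|I|$, where $|I|=\sum I_i$. These sets are closed, convex and Galois stable. Their intersection $C_0$ consists of the filtrations defined over $K_0$.

For $\gamma\in G(\bar K)$ put $\gamma^{-1}\tau(\gamma)=\sum c_It^I\in G(R_{\bar K})$. This is a finite sum. By the Leibniz rule, for $a\in A$,
$$\gamma\cdot a\in C_\epsilon\iff\text{each $c_I$ has $a$-weights}\ge-\epsilon|I|.\tag{4.1.1}$$

**Proposition 4.2.** *Let $x\in\mathcal B$ be rational and defined over $K^{1/p^N}$, and let $\kappa>0$. Then there is $n\in\mathbb Q_{\ge0}^d$ with the following properties.*

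1. *$\deg x\le(x^+,\nu(E))+w\cdot n+\kappa$.*
2. *For every $v\in\mathbb Q_{\ge0}^d$ there are a $v$-semistable graded homomorphism $\psi$ over $\bar K$ and a $(\psi,N)$-invariant $z\in\mathcal B(L_{\nu_v})$ of type $x^+$, such that $v\cdot n\le(z,\nu_v)$.*

*Proof.* *Step 1. Approximation.* Let $y_\epsilon$ be the projection of $x$ to $C_\epsilon$. As $\epsilon$ decreases to $0$, the numbers $\operatorname{dist}(x,y_\epsilon)$ increase and are bounded by $|x|$. By (1.1.2) and completeness, $y_\epsilon$ converges to the projection $y_0$ of $x$ to $C_0$.

Move $x$ and $y_0$ into a common translate of $A$. All filtrations with the same parabolic subgroup as $y_0$ lie in $C_0$. So $y_0$ is the average of $x$ over the stabilizer of $y_0$ in $W$, and $y_0^+\le x^+$. Lemma 1.4 gives $\deg y_0\le(x^+,\nu(E))$. By semicontinuity we can fix a rational $\epsilon>0$ such that $y=y_\epsilon$ satisfies
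$$\deg y\le(x^+,\nu(E))+\kappa .\tag{4.2.1}$$
By (4.1.1), $y$ is the projection of a rational vector to a rational polyhedron, so it is rational. By uniqueness it is Galois invariant. Hence it is defined over $K^{1/q}$ for some $q\ge p^N$.

*Step 2. The graded object.* Write $y=\gamma\cdot a$ with $a\in A$ and put $L=L_a$. We use $\gamma$ to identify $\operatorname{gr}_yV_{\bar K}$ with $V_{\bar K}$.

The operator $\nabla_I$ induces an operator $\theta_I$ of weight $-\epsilon|I|$ on $\operatorname{gr}_yV_{\bar K}$, which is $\bar K$-linear by the Leibniz rule. It is the component of $c_I$ of that weight. So $\theta=\sum\theta_It^I$ is the limit of $a(s)\big(\sum c_Is^{\epsilon|I|}t^I\big)a(s)^{-1}$ for $s\to0$, and $\theta\in G(R_{\bar K})$. By the composition rule $\theta$ is a homomorphism. It factors through $\alpha_q^d$, because $y$ is defined over $K^{1/q}$.

The filtration $\bar x=\operatorname{gr}_yx\in\mathcal B(L)$ is $(\theta,N)$-invariant, because $x$ is defined over $K_N$. If $\eta\in\mathcal B(L)$ is $\theta$-invariant, then $\gamma\cdot(a+s\eta)\in C_\epsilon$ for small $s>0$. To see this, change $\gamma$ by an element of $L(\bar K)$ so that $\eta\in A$, and use (4.1.1). Hence (1.2.1) gives
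$$(\bar x-a,\eta)\le0\quad\text{for all $\theta$-invariant }\eta\in\mathcal B(L).\tag{4.2.2}$$
If $E_L$ is the Levi bundle of $y$, then by (1.3.1)
$$\deg x\le\deg y+\deg_{E_L}(\bar x-a).\tag{4.2.3}$$

We check that $\theta$ is regular in codimension one. Let $X'$ be the normalization of $X$ in $K^{1/q}$. After removing subsets of codimension two, $X$ is smooth and $y$ is a filtration of the pull back $\mathcal V$ of $E(V)$ by subbundles. Let $\mathcal I$ be the ideal of the diagonal in $\mathcal R=\mathcal O_{X'}\otimes_{\mathcal O_X}\mathcal O_{X'}$. The map $\nabla(t)\colon\mathcal V\to\mathcal V\otimes\mathcal R$ is defined everywhere. It sends $\mathcal V^{\ge c}$ into the subbundle $\sum_j\mathcal V^{\ge c-\epsilon j/q}\otimes\mathcal I^j$, since it does so generically. Passing to associated graded bundles, we see that $\theta$ is a global section of $E_L(\operatorname{End}V)\otimes\operatorname{gr}_{\mathcal I}\mathcal R$.

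The bundle $\operatorname{gr}_{\mathcal I}\mathcal R$ is associated to $\Omega_{X'}$ by the $\mathrm{GL}_d$-module $k[s_1,\dots,s_d]/(s_1^q,\dots,s_d^q)$, where $s_i=t_i^{1/q}$. We now change the $s_i$ linearly over $\bar K$, so that they split the filtration $x_\infty$ of $\Omega_{X'}$ and $s_i$ has slope at most $w_i/q$. This composes $\theta$ with a linear automorphism of $\alpha_q^d$, which does not affect the properties established above.

*Step 3. Invariants.* We regard $\theta$ as a point of the $L\times\mathrm{GL}_d$-module
$$Y=\bigoplus_{I}(\operatorname{End}V)_{-\epsilon|I|}\,t^I,\qquad 0\ne I\in\Lambda_0\cap\tfrac1q\mathbb Z^d .$$
Choose an integer $m>0$ such that $m(\bar x-a)$ has integer weights. For an integer $c_0\gg0$ let $\xi$ span the line
$$(\det V)^{-c_0}\otimes\bigotimes_{c\in\mathbb Z,\ c>-c_0}\det V^{\ge c}_{m(\bar x-a)}$$
in the corresponding tensor product $M$ of $(\det V)^{-c_0}$ and exterior powers of $V$. For $\eta\in\mathcal B(L)$ the lowest $\eta$-weight of $\xi$ is $m(\bar x-a,\eta)$. On a cover of $X$, $\xi$ spans a line subbundle $\mathcal N\subset E_L(M)$ of degree $m\deg_{E_L}(\bar x-a)$.

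By (4.2.2), no one-parameter subgroup of $L$ drives $(\theta,\xi)$ to a limit in $Y\times0$. By [Ke], Theorem 1.4, the closure of the orbit $L\cdot(\theta,\xi)$ does not meet $Y\times0$. Grade $\mathcal A=\bar K[Y\times M]^L$ by the degree in $M$. Then $\mathcal A_0=\bar K$, because $-a$ contracts $Y$. The image of $(\theta,\xi)$ in $\operatorname{Spec}\mathcal A$ is not the vertex.

Let $Z$ be the closure of the orbit of $(\theta,\xi)$ under $L\times\mathbb G_m^d\times\mathbb G_m$. Here $\mathbb G_m^d\subset\mathrm{GL}_d$ is the diagonal torus and the last factor scales $M$. The image of $Z$ in $\operatorname{Spec}\mathcal A$ is a closed cone. Its projectivization is non-empty and projective, so it has a $\mathbb G_m^d$-fixed point. Let $(\theta',\xi')\in Z$ be a point with closed $L$-orbit lying over this fixed point. It has the following properties.

- $\theta'$ is a homomorphism to $G$, and $\xi'$ spans the line attached to $\bar x'-a$ for some $L$-conjugate $\bar x'$ of $\bar x$. Moreover, $\bar x'$ is $(\theta',N)$-invariant. Indeed, $\xi'\ne0$ and these conditions are closed.
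- The stabilizer of $\theta'$ in $L\times\mathbb G_m^d$ surjects onto $\mathbb G_m^d$, since each fibre of the quotient map contains only one closed orbit. A maximal torus of the stabilizer also surjects. So after conjugation by $L$, $\theta'$ has a grading $z_1,\dots,z_d$.
- There is a $\mathbb G_m^d$-eigenvector $f\in\mathcal A_e$, for some $e>0$, with $f(\theta',\xi')\ne0$. Then also $f(\theta,\xi)\ne0$.

In every monomial of $f$, the indices $I$ of the variables from $Y$ have the same sum. We write this sum as $em\cdot n$, which defines $n$.

Evaluation $Y\times M\to\mathcal A_e^*$ is an $L\times\mathrm{GL}_d$-equivariant polynomial map defined over $k$. Applied to the section $\theta$, it gives a morphism from $\mathcal N^{\otimes e}$ to the bundle associated to $\Omega_{X'}$ by the $\mathrm{GL}_d$-module $\mathcal A_e^*$. Since $f(\theta,\xi)\ne0$, the image has a non-zero component in a weight space of slope at most $em\,(w\cdot n)$. By 1.5 we get $e\deg\mathcal N\le em\,(w\cdot n)$, i.e.,
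$$\deg_{E_L}(\bar x-a)\le w\cdot n .$$
Together with (4.2.1) and (4.2.3) this proves (1).

*Step 4. The bound for $n$.* Apply Lemma 2.3 to $\theta'$, to $v$, and to the torus generated by $a,z_1,\dots,z_d$. After conjugating by an element of $L$, we get a $v$-contracting $\sigma\in A$ and a $v$-semistable $\psi$ with $\nu_v=-\sigma$. The filtrations $\sigma-sa$ with $s>0$ are also $v$-contracting for $\theta'$. So $(\sigma,a)\le0$.

Write $f$ in coordinates that are $T$-eigenvectors, and choose a monomial of $f$ that does not vanish at $(\theta',\xi')$. Since $f$ is $T$-invariant, the $\sigma$-weights of the components involved add up to zero. Hence
$$0\ge em\,(v\cdot n)+em\,(\bar x'-a,\sigma).$$
So $v\cdot n\le-(\bar x',\sigma)=(z,\nu_v)$, where $z=\operatorname{gr}_\sigma\bar x'$. This filtration is $(\psi,N)$-invariant and has type $x^+$, Q.E.D.

## 5. Instability of Frobenius pull backs

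*Proof of the inequalities in Theorems 0.2 and 0.3.* Given $\lambda$, choose $x$ as in Lemma 1.4(2) and apply Proposition 4.2. Since $x^+\le\lambda$, we have $(x^+,\pi)\le(\lambda,\pi)$ for every dominant $\pi$. In particular,
$$(\lambda,\nu_N(E))\le(\lambda,\nu(E))+w\cdot n+\kappa .$$
As $\kappa>0$ is arbitrary, it remains to bound $w\cdot n$.

Take $v=w$. By (2.2.1) we get $w\cdot n\le(z,\nu_w^{(N)})\le(\lambda,\pi)$, where $\pi\in\Sigma_N(w)$ is the type of $\nu_w^{(N)}$. This proves Theorem 0.3(1).

If $X$ is a curve, then $w=2g-2$. Take $v=1$. By Proposition 3.4 we get $n\le(\lambda,h)/2p^N$ for some $h\in\mathcal D_N$. By Theorem 3.3 and the discussion after Definition 2.2, this set is the same over $k$ and over $\bar K$. This proves the inequality in Theorem 0.2.

Finally let $\lambda=\tilde\alpha$ and let $v$ be the $i$-th unit vector. By Proposition 3.1 we get $n_i\le\langle\tilde\alpha,\nu_v^+\rangle\le1$. So $w\cdot n\le w_1+\dots+w_d$. Together with 1.5 this proves Theorem 0.3(3), Q.E.D.

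**Corollary 5.1.** *Every principal $G$-bundle satisfies $\nu_\infty(E)\le\nu(E)+w_1\rho^\vee/p$.*

*Proof.* In the above proof $w\cdot n\le(\lambda,\nu_w^+)$, and $\nu_w^+\le w_1\rho^\vee/p$ by Lemma 2.4, Q.E.D.

*Remark.* For semistable $E$ this is essentially due to Langer: the proof of [La], Theorem 6.3 shows that $\langle\alpha,\nu_\infty(E)\rangle\le w_1/p$ for simple roots $\alpha$. In the arXiv version the bound is stated for the slope of the elementary bundle of a maximal parabolic subgroup, but it holds only for its minimal slope. Indeed, for $p\ge3$ Theorem 0.1 gives a semistable $\mathrm{SL}_3$-bundle whose pull back has slopes $2g-2,\,0,\,2-2g$. These elementary bundles then have slope $3g-3$.

**Corollary 5.2.** *If $E$ is a semistable $G$-bundle on a curve of genus $g\ge2$, then $L_{\max}(E(\mathfrak g))<2g-2$.*

*Proof.* Apply Theorem 0.2 to the highest roots, with $N$ such that $\nu_N(E)=\nu_\infty(E)$, and use 1.5, Q.E.D.

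**5.3.** To describe $\mathcal D_1$ we need two published results.

(a) For a nilpotent $e\in\mathfrak g$ let $\sigma_e$ be the shortest filtration for which $e$ has weights $\ge2$. In every characteristic, the types of the $\sigma_e$ are exactly the characteristics of the nilpotent orbits in $\mathfrak g_{\mathbb C}$. This is the description of the Hesselink strata of $\mathfrak g$ due to Clarke and Premet [CP].

(b) For every integer $r\ge1$ the variety $\{x\in\mathfrak g_{\mathbb C}:(\operatorname{ad}x)^{2r}=0\}$ is the closure of one nilpotent orbit (see [UGA] and [Ar], where these orbits are listed).

**Proposition 5.4.** *The set $\mathcal D_1$ consists of the characteristics of the nilpotent orbits of $\mathfrak g_{\mathbb C}$ on which $(\operatorname{ad}x)^{2p}=0$. Its greatest element is $h_p$.*

*Proof.* For an orbit with characteristic $h$, the condition $(\operatorname{ad}x)^{2p}=0$ means that $\langle\alpha,h\rangle<2p$ for all roots. Note also that $-h\in Wh$, both for characteristics and for elements of $\mathcal D_1$. For $d=1$, the homomorphisms of level $1$ are the truncated exponentials $\exp(t^{1/p}e)$, where $e\in\mathfrak g$ and $e^{[p]}=0$.

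If $h\in\mathcal D_1$, then Theorem 3.3 and Lemma 2.3 give $e$ with $\sigma_e=-h$. So $h$ is a characteristic by (a).

Conversely, let $h$ be a characteristic with $\langle\alpha,h\rangle<2p$ for all roots. By (a) there is $e$ with $\sigma_e=-h$. Let $e_0$ be its component of $h$-weight $-2$. Then $e_0^{[p]}$ has weight $-2p$, so it vanishes. By (1.2.1), $\exp(t^{1/p}e_0)$ with the grading $h/2p$ is semistable. Hence $h\in\mathcal D_1$ by Theorem 3.3.

If $x\in\mathfrak g_{\mathbb C}$ has characteristic $h$, then $\langle\lambda,h\rangle+1$ is the order of nilpotency of $x$ on the simple module of highest weight $\lambda$. This order cannot increase under specialization. So the last assertion follows from (b), Q.E.D.

The inequality in Theorem 0.1 is therefore the case $N=1$ of Theorem 0.2.

## 6. Extremal bundles

**Lemma 6.1.** *Let all $w_i>0$ and let $\psi$ be a $w$-semistable graded homomorphism over $k$. Assume that, for some choice of $u_1,\dots,u_d$, the bundle $E$ has a trivialization over $\bar K$ in which $x_\infty=\nu_w$ and each $\nabla_I$ acts on the constant vectors by $\psi_I$. Then every $x$ defined over $K_N$ satisfies*
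$$\deg x\le\big(x^+,(\nu_w^{(N)})^+\big).$$
*In particular, $\nu(E)=0$.*

*Proof.* In this trivialization $\nabla_I=\sum_{J+J'=I}\psi_{J'}\partial_J$, where $\partial_J$ acts on the coordinates. The terms with $J\ne0$ lower the $\nu_w$-weight by less than $w\cdot I$. So $\bar x=\operatorname{gr}_{\nu_w}x$ is $(\psi,N)$-invariant. By Lemma 1.4 and (2.2.1),
$$\deg x\le(x,\nu_w)=(\bar x,\nu_w)\le(\bar x,\nu_w^{(N)}).$$
For $N=0$ and $x=x_0$ we get $|\nu(E)|^2\le0$, Q.E.D.

*End of the proof of Theorem 0.1.* Every curve of genus $g\ge2$ carries a semistable rank two bundle $\mathcal W$ with trivial determinant such that $F^*\mathcal W$ has a line subbundle of degree $g-1$. For odd $p$ this is the existence of dormant opers (see [Mo], [JP]). For $p=2$ one takes a twist of the Frobenius direct image of a line bundle of degree $1-g$ (see [JRXY]).

Let $\phi\colon\mathrm{SL}_2\to G$ have cocharacter $h_p$, and let $E$ be obtained from $\mathcal W$ by extension of structure group. Then $F^*E$ has a reduction to $P(h_p)$ whose Levi bundle is induced from a line bundle of degree $g-1$ by the central cocharacter $h_p$. This is the strong canonical reduction, so $\nu(F^*E)=(g-1)h_p$.

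In a unimodular basis $e_1,e_2$ of $\mathcal W_K$, the line subbundle is spanned by $e_1+fe_2$ with $f\in K^{1/p}\setminus K$. Take $u_1=f^p$. In the trivialization of $E$ induced by the basis $e_1+fe_2,\ e_2$, the operator $\nabla(t)$ acts on constant vectors by the homomorphism $\psi$ of Theorem 3.3. By Lemma 6.1 we have $\nu(E)=0$, Q.E.D.

**Theorem 6.2.** *Let $w\in\mathbb Q_{>0}^d$ and let $\psi$ be a $w$-semistable graded homomorphism that factors through $\alpha_q^d$. Let $n\ge4$ be a multiple of $q$ such that all $n\nu_i\in X_*(T)$, and let $C$ be the projective plane curve $x^n-x=y^{n-1}$. Then $X=C^d$ has a polarization for which the slopes of $\Omega_X$ are $cw$ for some $c>0$, and a $G$-bundle $E$ such that*
$$\nu_N(E)=c\,(\nu_w^{(N)})^+\quad\text{for all }N\ge0 .$$

*Proof.* These curves are familiar from counterexamples to Kodaira vanishing (see [Mu]). On the affine part of $C$, the function $y$ is an étale coordinate. There is one point $\infty$ at infinity. Near it the equation reads $\xi^n-\xi\zeta^{n-1}=\zeta$, where $\xi=x/y$ and $\zeta=1/y$. So $C$ is smooth, $\xi$ is a local parameter at $\infty$, and $\zeta$ vanishes there to order $n$. Hence
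$$y=\xi^{-n}+\xi^{1-n}\zeta^{n-2}=\xi^{-n}+b^ny',$$
where $b=\xi^{n-3}$ and $y'$ is a local parameter at $\infty$. We use $y'$ as the coordinate on a small neighbourhood of $\infty$. Since $dy=b^ndy'$, we have $\Omega_C=\mathcal O_C(n(n-3)\infty)$.

Let $D_i\subset X$ be the pull back of $\infty$ from the $i$-th factor. Polarize $X$ by $H=\sum m_iD_i$, with $m_i$ proportional to $1/w_i$. The degree of $D_i$ is proportional to $\prod_{j\ne i}m_j$, hence to $w_i$. After rescaling $w$ we can assume that $c=1$.

Over each product of charts, with coordinates $y_1,\dots,y_d$, the cover $X'\to X$ given by $K^{1/q}$ is obtained by adjoining the $y_i^{1/q}$. On the trivial $G$-bundle over this part of $X'$, with section $e$, define a descent datum by $\nabla(t)e=e\,\psi(t)$. Here the $t_i$ are formed from the $y_i$ as in 4.1. The cocycle condition holds because $\psi$ is a homomorphism with constant coefficients.

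When we change the $i$-th chart, we have $t_i^{1/q}=b^{n/q}t_i'^{1/q}$. By homogeneity of $\psi$, the gluing $e'=e\cdot(n\nu_i)(b)^{-1}$ respects the descent data. So we obtain a $G$-bundle $E$ on $X$.

The pull back of $E$ to $X'$ reduces to $T$, and a character $\chi$ gives the pull back of $\mathcal O_X\big(n(n-3)\sum\langle\chi,\nu_i\rangle D_i\big)$. This line bundle has degree $\langle\chi,\nu_w\rangle$. Hence $x_\infty=\nu_w$, and $\deg\eta=(\eta,\nu_w)$ for all $\eta\in A$.

Fix $N$ and put $\eta=\nu_w^{(N)}$. By uniqueness, $\eta$ is fixed by the torus generated by the $\nu_i$. After conjugating $\psi$ by the centralizer of this torus, which does not change $E$, we have $\eta\in A$. This filtration is preserved by the $\nabla_I$ with $I\in\Lambda_N$, so it is defined over $K_N$. By (2.2.1) and Lemma 1.4,
$$|\eta|^2=\deg\eta\le(\eta^+,\nu_N(E)).$$
On the other hand, Lemma 6.1 applied to $x_N$ gives $|\nu_N(E)|^2\le(\nu_N(E),\eta^+)$. Adding these inequalities we get $\nu_N(E)=\eta^+$, Q.E.D.

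This proves Theorem 0.3(2). Together with Theorem 3.3, it also proves the second assertion of Theorem 0.2.

*Remark.* The term $w_1+\dots+w_d$ in Theorem 0.3(3) cannot be replaced by a smaller multiple of itself, in any dimension. Let $V=k[t_1^{1/q},\dots,t_d^{1/q}]/(t_1,\dots,t_d)$ and $G=\mathrm{GL}(V)$. Let $\psi$ be the action by translations, and give $t^I$ the $\nu_i$-weight $I_i-(q-1)/2q$.

An invariant $\nu_w$-graded subspace degenerates to an invariant subspace spanned by monomials. In each variable, the polynomials in $t_i^{1/q}$ of degree $<q$ form an $\mathrm{SL}_2$-module. So, as in the proof of Theorem 3.3, the $\nu_i$-weights of this subspace have non-positive sum. Thus $\psi$ is $w$-semistable, and
$$\langle\tilde\alpha,\nu_w^+\rangle=(1-1/q)(w_1+\dots+w_d).$$
It remains to apply Theorem 6.2 and let $q$ grow.

## References

[Ar] T. Arakawa, *Associated varieties of modules over Kac–Moody algebras and $C_2$-cofiniteness of W-algebras*, Int. Math. Res. Not. (2015), 11605–11666.

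[Be] K. A. Behrend, *Semi-stability of reductive group schemes over curves*, Math. Ann. **301** (1995), 281–305.

[CP] M. C. Clarke, A. Premet, *The Hesselink stratification of nullcones and base change*, Invent. Math. **191** (2013), 631–669.

[CH] F. Coiai, Y. I. Holla, *Extension of structure groups of principal bundles in positive characteristic*, J. Reine Angew. Math. **595** (2006), 1–24.

[Co] C. Cornut, *Filtrations and buildings*, Mem. Amer. Math. Soc. **266** (2020), no. 1296.

[Ha] G. Harder, *Halbeinfache Gruppenschemata über vollständigen Kurven*, Invent. Math. **6** (1968), 107–149.

[JP] K. Joshi, C. Pauly, *Hitchin–Mochizuki morphism, opers and Frobenius-destabilized vector bundles over curves*, Adv. Math. **274** (2015), 39–75.

[JRXY] K. Joshi, S. Ramanan, E. Z. Xia, J.-K. Yu, *On vector bundles destabilized by Frobenius pull-back*, Compositio Math. **142** (2006), 616–630.

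[Ke] G. R. Kempf, *Instability in invariant theory*, Ann. of Math. **108** (1978), 299–316.

[La] A. Langer, *Semistable principal $G$-bundles in positive characteristic*, Duke Math. J. **128** (2005), 511–540; arXiv:math/0312260.

[Mc] G. J. McNinch, *Optimal SL(2)-homomorphisms*, Comment. Math. Helv. **80** (2005), 391–426.

[Mo] S. Mochizuki, *Foundations of $p$-adic Teichmüller theory*, Amer. Math. Soc., 1999.

[Mu] S. Mukai, *Counterexamples to Kodaira's vanishing and Yau's inequality in positive characteristics*, Kyoto J. Math. **53** (2013), 515–532.

[RR] S. Ramanan, A. Ramanathan, *Some remarks on the instability flag*, Tohoku Math. J. **36** (1984), 269–291.

[Se] G. M. Seitz, *Unipotent elements, tilting modules, and saturation*, Invent. Math. **141** (2000), 467–502.

[SB] N. I. Shepherd-Barron, *Semi-stability and reduction mod $p$*, Topology **37** (1998), 659–664.

[Si] C. Simpson, *Iterated destabilizing modifications for vector bundles with connection*, Contemp. Math. **522** (2010), 183–206.

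[Su] X. Sun, *Remarks on semistability of $G$-bundles in positive characteristic*, Compositio Math. **119** (1999), 41–52.

[Tr] V. Trivedi, *Frobenius pull backs of vector bundles in higher dimensions*, arXiv:1011.1971.

[UGA] University of Georgia VIGRE Algebra Group, *Varieties of nilpotent elements for simple Lie algebras I: good primes*, J. Algebra **280** (2004), 719–737.

[Wa] Y. Wakabayashi, *Frobenius pull-back of parabolic bundles and dormant opers*, arXiv:2408.12267.

[Zh] Y. Zhao, *Maximally Frobenius-destabilized vector bundles over smooth algebraic curves*, arXiv:1408.5117.
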